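\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Def}{Definition}[section]
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\tp}{\tilde p}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Thermodynamic limit of critical form factors\\[4pt] in the massless XXZ chain at zero magnetic field}

\vspace{25pt}
{\bf Abstract}

\vspace{10pt}
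\parbox{13cm}{\small We determine the large-size behavior of the leading form factors of the half-filled XXZ chain for every anisotropy $-1<\Delta<1$. The squared form factor of $\sigma^+$ between the ground state and the lowest state of spin one decays as a power of the size, and its amplitude is the constant predicted by Lukyanov and Zamolodchikov. The same formula holds in every sector of fixed spin. In sectors of sufficiently large fixed spin we also obtain the Umklapp form factor of $\sigma^z$, with Lukyanov's amplitude, and we compute the overlaps of twisted ground states. No hypothesis on the Bethe roots is made. We prove that the extremal roots converge to the spectrum of a Schr\"odinger operator, and we evaluate the Gaudin and Slavnov determinants through two difference equations.}
\end{center}

\section{Introduction}

Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{KKMST09,KKMST11} found the large-$M$ behavior of the particle-hole form factors of the periodic chain of even length
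\begin{equation}\label{ham}
H=\sum_{k=1}^M\bigl(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1}+\Delta(\sigma^z_k\sigma^z_{k+1}-1)\bigr)-\frac h2\sum_{k=1}^M\sigma^z_k ,\qquad |\Delta|<1,
\end{equation}
in a field $h>0$. A squared form factor decays as a power of $M$. Its amplitude contains Fredholm determinants attached to the Fermi zone. This analysis was later extended to bound states \cite{Koz17}, and the properties of the Bethe roots on which it rests were proved in \cite{Koz18}. It requires a bounded Fermi zone, and therefore excludes $h=0$.

The present article treats $h=0$. Here the roots spread over an interval of length of order $\log M$, and the extremal ones remain discrete in the limit. On the other hand, the amplitudes are expected to have closed forms. These were predicted by Lukyanov and Zamolodchikov \cite{LZ}, Lukyanov \cite{Luk} and Lukyanov and Terras \cite{LT}, by comparison with the XYZ chain and with a conjectured formula for the sine-Gordon model. Recovering them from the Bethe Ansatz is listed as an unsolved problem in \cite{KKMST09}, where agreement is checked to second order around $\Delta=0$. Numerical agreement was found in \cite{DGK14}.

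Several results at zero field are related to this question. Quantitative condensation of the roots is proved in \cite{DKKMT}. The two-spinon form factors of the XXX chain are computed from determinants in \cite{KK}. Conjectures on the norms of Bethe states are given in \cite{KL}. Convergence of the six-vertex height function to the Gaussian free field is proved in \cite{DKLM}, in the range corresponding to $\frac12\le\Delta\le1$. To our knowledge the predicted amplitudes have not been derived for the interacting chain. We prove them for the form factors described in the abstract, for all $|\Delta|<1$.

The proof combines several known ideas. We write the scalar products as determinants of the type introduced by Dugave, G\"ohmann and Kozlowski \cite{DGK13}, and free one parameter $s$ in their kernel. The extremal roots are described by the differential equation of Dorey and Tateo \cite{DT} and Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}; we prove this convergence, whose expected form is explained in \cite{KL}. Integrals of products of solutions of that equation solve the linear problem attached to the determinant. This gives two difference equations in $s$. Related uses of the differential equation appear in \cite{BSm,AB}, and a shift relation for one-point functions was obtained from the fermionic basis in \cite{JMS}. As in Teschner's treatment of Liouville theory \cite{Tes}, two incommensurate shifts determine the solution up to a constant. We find the constant by sending $s$ to $i\infty$.

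Section~\ref{states} introduces the states and section~\ref{results} gives the results. In section~\ref{finite} the form factors are reduced to determinants. The limits of the roots and of the determinants are taken in sections~\ref{roots} and~\ref{dets}, and the amplitudes are computed in section~\ref{amp}. Appendix~\ref{ode} treats the differential equation and appendix~\ref{gas} the limit $s\to i\infty$.

\section{Space of states of the model\label{states}}

We use the algebraic Bethe Ansatz in the conventions of \cite{KKMST11}, and set $h=0$,
\[
\Delta=\cos\zeta,\qquad \nu=\zeta/\pi\in(0,1),\qquad \eta=1-\nu,\qquad F^\pm(\la)=F(\la\pm i\zeta).
\]
The vacuum eigenvalues are $a(\la)=\sinh^M(\la-i\zeta/2)$ and $d(\la)=\sinh^M(\la+i\zeta/2)$. The bare momentum and phase are the odd continuous functions
\[
p_0(\la)=i\log\frac{\sinh(i\zeta/2+\la)}{\sinh(i\zeta/2-\la)},\qquad
\vartheta(\la)=i\log\frac{\sinh(i\zeta+\la)}{\sinh(i\zeta-\la)} .
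\]
Fix an integer $S\ge0$, the total spin, and a real twist $\alpha$ such that
\begin{equation}\label{pLR}
p_L=\eta S+\alpha\ge0,\qquad p_R=\eta S-\alpha\ge0 .
\end{equation}
Let $N=M/2-S$. For real $\la_1,\dots,\la_N$ put $Q(\la)=\prod_j\sinh(\la-\la_j)$ and $n(\la)=\#\{j:\la_j<\la\}$, and define the counting function
\[
\xi(\la)=\frac1{2\pi}\Bigl(Mp_0(\la)-\sum_k\vartheta(\la-\la_k)\Bigr)+\frac N2-\alpha .
\]
Thus $e^{2\pi i\xi}=e^{-2\pi i\alpha}aQ^+/(dQ^-)$, $\xi(-\infty)=-p_L$ and $\xi(+\infty)=N+p_R$. The Bethe equations of the $\alpha$-twisted ground state are
\begin{equation}\label{BE}
\xi(\la_j)=j-\tfrac12,\qquad j=1,\dots,N .
\end{equation}
The vector $\psi_{S,\alpha}=\prod_jB(\la_j)|0\rangle$ is then an eigenvector of the transfer matrix with twist $e^{2\pi i\alpha}$. Its eigenvalue $\tau$ satisfies $\tau Q=aQ^++e^{2\pi i\alpha}dQ^-$.

\begin{Def}
A real solution of \eqref{BE} is regular if $\xi'>0$ at every point where $\frac12\le\xi\le N-\frac12$.
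\end{Def}

\begin{prop}\label{exist}
For $M$ large, locally uniformly in $(\zeta,\alpha)$, the system \eqref{BE} has a unique regular solution. It is real analytic in $(\zeta,\alpha)$. For $\alpha=0$ the set of roots is symmetric, and $\psi_{S,0}$ is the ground state of \eqref{ham} in the sector of spin $S$.
\end{prop}

The proof is in section~\ref{roots}. From now on $\psi_{S,\alpha}$ refers to this solution. The state $\psi_{S,1}$ is the Umklapp excitation of $\psi_{S,0}$: it has one hole on the left Fermi boundary and one particle on the right one. The reflection $\la\to-\la$, $\alpha\to-\alpha$ exchanges the two edges of the root distribution, so most arguments are written for the left edge only.

\section{The main results\label{results}}

Define
\begin{equation}\label{beps}
b=\frac{\Ga\bigl(\frac{\eta}{2\nu}\bigr)}{2\sqrt\pi\,\Ga\bigl(\frac1{2\nu}\bigr)},\qquad \ve=\frac{2\pi b}{M},
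\end{equation}
and, for $|\Re s|<1$,
\begin{equation}\label{E}
\cE(s)=\exp\int_0^\infty\frac{d\om}\om\left(\frac{\sinh^2 s\om}{2\sinh\om\,\sinh\eta\om\,\cosh\nu\om}-\frac{s^2}{2\eta}e^{-2\om}\right).
\end{equation}
The amplitudes predicted in \cite{LZ,Luk,LT} are
\begin{align}
A&=\frac{b^\eta}{2\nu^2}\exp\left\{-\int_0^\infty\frac{d\om}\om\left(\frac{\sinh\eta\om}{\sinh\om\,\cosh\nu\om}-\eta e^{-2\om}\right)\right\}
=\frac{b^\eta}{2\nu^2\,\cE(\eta)^2},\label{A}\\
A_z&=\frac{8b^{1/\eta}}{\pi^2}\exp\int_0^\infty\frac{d\om}\om\left(\frac{\sinh(2\eta-1)\om}{\sinh\eta\om\,\cosh\nu\om}-\frac{2\eta-1}\eta e^{-2\om}\right)
=\frac{8b^{1/\eta}}{\pi^2}\,\frac{\cE(\eta)^2}{\cE(\nu)^2}.\label{Az}
\end{align}
They are the expected coefficients of $(-1)^mm^{-\eta}$ in $\langle\sigma^x_1\sigma^x_{m+1}\rangle$ and of $(-1)^mm^{-1/\eta}$ in $\langle\sigma^z_1\sigma^z_{m+1}\rangle$.

\begin{thm}\label{main}
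Let $-1<\Delta<1$, and let $M\to\infty$ with $S$ and the twists fixed.

\noindent{\rm(a)} For every $S\ge0$,
\[
\cS^+:=\frac{|\langle\psi_{S+1,0}|\sigma^+_m|\psi_{S,0}\rangle|^2}{\|\psi_{S+1,0}\|^2\,\|\psi_{S,0}\|^2}\sim\frac A2\Bigl(\frac{2\pi}M\Bigr)^{\eta}.
\]
{\rm(b)} For every $S\ge1/\eta$,
\[
\frac{|\langle\psi_{S,1}|\sigma^z_m|\psi_{S,0}\rangle|^2}{\|\psi_{S,1}\|^2\,\|\psi_{S,0}\|^2}\sim\frac{A_z}2\Bigl(\frac{2\pi}M\Bigr)^{1/\eta}.
\]
{\rm(c)} If $|\alpha|,|\tilde\alpha|\le\eta S$ and $\beta=\tilde\alpha-\alpha\in(-1,1)$, then
\[
\cS^z:=\frac{|\langle\psi_{S,\tilde\alpha}|\psi_{S,\alpha}\rangle|^2}{\|\psi_{S,\tilde\alpha}\|^2\,\|\psi_{S,\alpha}\|^2}\sim\frac{\ve^{\beta^2/\eta}}{\cE(\beta)^2}.
\]
\end{thm}

The exponents are $\theta_{+-}(0)$ and $\theta_{zz}(1)$ of \cite{KKMST11} at the zero-field value $(2\eta)^{-1/2}$ of the dressed charge. The amplitudes contain no Fredholm determinant and do not depend on $S$. The case $S=0$ of (a) concerns the absolute ground state. The restriction in (b) is condition \eqref{pLR} for the Umklapp state. At $\Delta=0$, part (b) gives the free-fermion value $4/M^2$.

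\section{Form factors and scalar products\label{finite}}

Consider two states, $\psi=\psi_{S,\alpha}$ with roots $\la_j$ and $\tilde\psi=\psi_{\tilde S,\tilde\alpha}$ with roots $\mu_j$. A tilde marks the quantities attached to $\tilde\psi$. Put
\[
\beta=\tilde\alpha-\alpha+\tilde N-N,\qquad \rho=e^{-i\pi\beta}\,\tilde\tau/\tau,\qquad \phi_0=\tilde Q/Q .
\]
The function $\rho$ is real on $\R$. We attach to $\la_j$ the weight
\begin{equation}\label{w}
w_j=\xi'(\la_j)\rho(\la_j)=\frac{e^{-i\pi\beta}\,\tilde\tau Q'}{2\pi i\,aQ^+}(\la_j)
=\frac{e^{-i\pi\beta}\phi_0^+(\la_j)-e^{i\pi\beta}\phi_0^-(\la_j)}{2\pi i\operatorname{Res}_{\la_j}\phi_0},
\end{equation}
the last form being valid when $\la_j\notin\{\mu\}$. Define
\begin{equation}\label{D}
k_s(\la)=\frac1{2\pi i}\left(\frac{e^{-i\pi s}}{\sinh(\la-i\zeta)}-\frac{e^{i\pi s}}{\sinh(\la+i\zeta)}\right),\qquad
\cD_{\la\mu}(s)=\det_N\bigl(w_j\delta_{jk}+k_s(\la_j-\la_k)\bigr).
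\end{equation}
Since $k_s(-\la)=k_{-s}(\la)$, the determinant is even and $2$-periodic in $s$. We define $\cD_{\mu\la}$ by exchanging the states, and $\cD_{\la\la}$, $\cD_{\mu\mu}$ by taking them equal. The Gaudin determinant is $\cD_{\la\la}(\nu)$.

\subsection{The linear problem}

Given $t$, consider functions
\begin{equation}\label{phi}
\phi(\la)=c+\sum_jr_j\bigl(\coth(\la-\la_j)+1\bigr),\qquad f=\frac1{2\pi i}\bigl(e^{-i\pi t}\phi^+-e^{i\pi t}\phi^-\bigr).
\end{equation}
The linear problem is the system $w_jr_j=f(\la_j)$. If no weight vanishes, we put $m=\sum_j\delta_{\la_j}/w_j$, and the system takes either of the forms
\begin{equation}\label{LP}
f+(e^{\la}k_{\nu-t})*(fm)=f(-\infty),\qquad f+(e^{-\la}k_{-\nu-t})*(fm)=f(+\infty),
\end{equation}
with $f(-\infty)=-c\sin(\pi t)/\pi$. The two kernels differ by the constant $2\sin(\pi t)/\pi$. The formula for a rank-one perturbation of a determinant therefore gives
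\begin{equation}\label{rank1}
\frac{\cD_{\la\mu}(\nu+t)}{\cD_{\la\mu}(\nu-t)}=\frac{f(+\infty)}{f(-\infty)} .
\end{equation}
For $t=\eta$, integrate $e^\la\phi(\la)\bigl(1-\tanh\frac{\la-\la_0}\nu\bigr)$ around the strip $|\Im\la|<\zeta$, with $\la_0$ real. This gives
\begin{equation}\label{Psi}
\Psi(\la_0):=\sum_\pm e^{\la_0\pm i\zeta/2}\phi(\la_0\pm i\zeta/2)=\frac1\nu\int\Bigl(1-\tanh\frac{\la-\la_0}\nu\Bigr)e^\la f(\la)\,\bigl(m(d\la)-d\la\bigr).
\end{equation}

\subsection{Determinant representations}

\begin{prop}\label{rep}
{\rm(i)} Let $\tilde S=S$ and $\Theta=e^{2\sum_j(\la_j-\mu_j)}$. Then
\begin{equation}\label{Theta}
\cD_{\la\mu}(\nu+\beta)=\Theta\,\cD_{\la\mu}(\nu-\beta),\qquad \cD_{\mu\la}(\nu+\beta)=\Theta\,\cD_{\mu\la}(\nu-\beta),
\end{equation}
\begin{equation}\label{Sz}
\cS^z=\frac{\cD_{\la\mu}(\nu-\beta)\,\cD_{\mu\la}(\nu+\beta)}{\cD_{\la\la}(\nu)\,\cD_{\mu\mu}(\nu)} .
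\end{equation}
{\rm(ii)} Let $\psi=\psi_{S+1,0}$ and $\tilde\psi=\psi_{S,0}$, and suppose $\cD_{\la\mu}(\nu-\eta)\ne0$. Let $\phi$ solve the linear problem with $t=\eta$ and $c=1$. Then
\begin{equation}\label{S+}
\cS^+=\frac{|\Psi(0)|^2}{4\sin^2\zeta}\,\frac{|\cD_{\la\mu}(\nu-\eta)\,\cD_{\mu\la}(\nu-\eta)|}{\cD_{\la\la}(\nu)\,\cD_{\mu\mu}(\nu)} .
\end{equation}
\end{prop}

\begin{proof}
Let $\cB F=aF^++e^{2\pi i\tilde\alpha}dF^--\tilde\tau F$, so that $\cB\tilde Q=0$. Slavnov's formula \cite{Sla,KMT}, see also \cite[appendix B]{KKMST11}, reads
\begin{equation}\label{slav}
\langle\tilde\psi|\prod_{j=1}^{\tilde N}B(z_j)|0\rangle=(-1)^{\tilde N}\,\frac{\prod_kd(\mu_k)\;\det\bigl[\cB\bigl(\tilde Q\coth(\cdot-\mu_k)\bigr)(z_j)\bigr]}{\prod_{j>k}\sinh(\mu_j-\mu_k)\sinh(z_k-z_j)} .
\end{equation}
The functions $\tilde Q\coth(\cdot-\mu_k)$ form a basis, modulo $\tilde Q$, of the span of the exponentials $e^{(\tilde N-2l)\la}$, $0\le l\le\tilde N$. The coordinates of $F$ in this basis are $F(\mu_k)/\tilde Q'(\mu_k)$.

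(i) Take $z_j=\la_j$ and pass to the basis $Q(\coth(\cdot-\la_l)\pm1)$. The change of basis is a Cauchy determinant. For $\phi$ as in \eqref{phi} with $t=\beta$,
\[
\cB(Q\phi)(\la_j)=2\pi i\,e^{i\pi\beta}(aQ^+)(\la_j)\bigl(f(\la_j)-w_jr_j\bigr).
\]
The Bethe equations give $\prod a(\la_j)=e^{2\pi iN\alpha}\prod d(\la_j)$. With $\cN_\la=\prod_j2\pi i\,Q^+(\la_j)/Q'(\la_j)$ we obtain
\begin{equation}\label{sp}
\langle\tilde\psi|\psi\rangle=e^{i\pi N(\alpha+\tilde\alpha)}\prod_jd(\la_j)d(\mu_j)\cdot\cN_\la\,\Theta^{\pm1/2}\,\cD_{\la\mu}(\nu\mp\beta).
\end{equation}
This formula, its version with the states exchanged, and its case $\tilde\psi=\psi$ give \eqref{Theta} and \eqref{Sz}.

(ii) By the solution of the inverse problem \cite{KMT}, $\sigma_m^-$ may be replaced by $B(-i\zeta/2)/a(-i\zeta/2)$ up to a phase. Take $z=(\la_1,\dots,\la_N,-i\zeta/2)$, and the basis formed by the functions $e^\la Q(\coth(\cdot-\la_l)+1)$ and $e^\la Q\phi$. Both sets of roots are symmetric. Hence the change of basis, a bordered Cauchy determinant, has modulus $\prod_{j>k}|\sinh(\la_j-\la_k)|/\prod_{j>k}|\sinh(\mu_j-\mu_k)|$. For any function of the form \eqref{phi} with $t=\eta$,
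\[
\cB(e^\la Q\phi)(\la_j)=2\pi i\,e^{\la_j}(aQ^+)(\la_j)\bigl(w_jr_j-f(\la_j)\bigr).
\]
So the last column vanishes except for its last entry. At $-i\zeta/2$ we have $\tau=-\tilde\tau=(-1)^Na$, so this entry is $\pm(aQ)(-i\zeta/2)\Psi(0)$. Dividing by the norms,
\[
\cS^+=|\Psi(0)|^2\,\frac{|\cN_\la|\,|\cD_{\la\mu}(\nu-\eta)|^2}{|\cN_\mu|\,\cD_{\la\la}(\nu)\,\cD_{\mu\mu}(\nu)} .
\]
It remains to prove
\begin{equation}\label{recip}
4\sin^2\zeta\;|\cN_\la\cD_{\la\mu}(\nu-\eta)|=|\cN_\mu\cD_{\mu\la}(\nu-\eta)| .
\end{equation}
The scalar product is symmetric in the two sets of parameters. For sets of equal size, \eqref{sp} therefore implies
\[
\cN_\la\cD_{\la\mu}(\nu+\beta)=\cN_\mu\cD_{\mu\la}(\nu+\beta).
\]
The symmetry and \eqref{slav} hold for arbitrary functions $a,d$, and the Bethe equations only prescribe $a/d$ at the roots. Thus this identity holds for generic $\{\la\}$, $\{\mu\}$ and $\beta$, with the weights given by the last expression in \eqref{w}.

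Apply it with $\beta=1+\nu$ and an additional root $\la_{N+1}\to+\infty$. The function $\phi_0$ acquires a factor proportional to $e^\la$, so the other weights tend to those of our pair of states, for which $\beta=1$. Also $\nu+\beta\equiv\nu-\eta$ modulo $2$. The new row decouples, and $w_{N+1}\to1/(\pi\sin\zeta)$, so its diagonal entry tends to $(1-\cos2\zeta)/(\pi\sin\zeta)$. Finally, $|\cN_\la|$ acquires the factor $2\pi\sin\zeta$. This proves \eqref{recip} when the two sets are disjoint. They are disjoint at $\zeta=\pi/2$, so the general case follows by analyticity in $\zeta$.
\end{proof}

\section{Thermodynamic limit of the Bethe roots\label{roots}}

Constants $c,C,\delta>0$ are independent of $M$ and locally uniform in the parameters. Let $K=\vartheta'/2\pi$. It has constant sign, and
\[
\hat K(\om)=\frac{\sinh\pi(\eta-\frac12)\om}{\sinh\frac12\pi\om},\qquad \|K\|_1=|2\eta-1|<1 .
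\]
Define $R$ by $\hat R=\hat K/(1+\hat K)$, and put
\[
\xi_0(\la)=\frac M\pi\arctan e^{\la/\nu},\qquad u=\xi-n .
\]
Since $\xi_0+K*\xi_0=Mp_0/2\pi+M\eta/2$, the counting function satisfies
\begin{equation}\label{NL}
\xi=\xi_0-p_L+K*(\xi_0-n)=\xi_0-\frac{p_L}{2\eta}+R*u .
\end{equation}
Let $e^{-\Lambda/\nu}=\ve/2$. In the edge variable $x=\la+\Lambda$, the function $\xi_0$ tends to $be^{x/\nu}$. The \emph{half-line system} with parameter $p\ge0$ consists of \eqref{NL}, with $\xi_0=be^{x/\nu}$ and $p_L=p$, together with $\xi(x_j)=j-\frac12$ for all $j\ge1$. Here $n$ counts the points $x_j$, and $n-\xi_0$ is required to be bounded. A solution is regular if $\xi'>0$ wherever $\xi\ge\frac12$. For the half-line system we put $N=\infty$.

\subsection{Existence of the states}

\begin{lemma}\label{apriori}
For any real solution of \eqref{BE}, $|n-\xi_0|\le C$ on $\R$, $|\xi-\xi_0|\le C$ in a fixed strip around $\R$, and $|\la_j|\le\Lambda+C$. The first two bounds also hold for the half-line system.
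\end{lemma}

\begin{proof}
Let $B_0=\sup|\xi-\xi_0|$. Then $|\xi_0(\la_j)-j+\frac12|\le B_0$, so $|n-\xi_0|\le B_0+\frac12+S$. By \eqref{NL}, $B_0\le p_L+|2\eta-1|(B_0+\frac12+S)$. This bounds $B_0$, and the analyticity of $K$ gives the bound in a strip.

Suppose that along a sequence of solutions exactly $k\ge1$ of the numbers $\la_j+\Lambda$ tend to $-\infty$, while the others stay bounded below. The first bound shows that $k$ is bounded. Sum \eqref{NL} over these roots. As $\vartheta$ is odd, we get $k^2/2\le-kp_L-k^2(\eta-\frac12)+o(1)$, which is impossible.
\end{proof}

A regular solution satisfies
\begin{equation}\label{floor}
n=\min\bigl(N,\max(0,\lfloor\xi+\tfrac12\rfloor)\bigr)\quad\text{almost everywhere}.
\end{equation}
This property passes to limits. If $\eta\le\frac12$, then $K\le0$ and every solution is regular. For $\eta>\frac12$ we use the following converse.

\begin{lemma}\label{reg}
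Let $\eta>\frac12$. A solution satisfying \eqref{floor} is regular, both for the half-line system and for \eqref{BE} with $M$ large.
\end{lemma}

\begin{proof}
We have
\[
\hat R(\om)=\frac1{2\cosh\frac12\pi\nu\om}\cdot\frac{\sinh\pi(\eta-\frac12)\om}{\sinh\frac12\pi\eta\om}.
\]
Each factor is the Fourier transform of a positive even function that decreases on $\R_+$. Hence $R$ is such a function too. Moreover $\int R=1-\frac1{2\eta}$, and $R(0)\le\frac1{2\pi\nu}$ because the second factor is at most $1$.

Write $p=p_L$. If $\inf u<-\frac12$, then \eqref{floor} and \eqref{NL} give $\inf u=\inf\xi\ge(1-\frac1{2\eta})\inf u-\frac p{2\eta}$. Thus $u\ge-\max(\frac12,p)$. Also $u\le\frac12$, except near and beyond the right edge, where $u$ is bounded.

By Lemma~\ref{apriori}, $\xi'>0$ wherever $\xi_0'$ is large. It is therefore enough to consider points with $x\le C$ and $\xi\ge\frac12$. At such a point \eqref{NL} gives $\xi_0\ge\frac{1+2p}{4\eta}-o(1)$, and
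\[
\nu\xi'\ge\xi_0-\nu R(0)(1+p)-o(1)\ge\frac{1+2p}4-\frac{1+p}{2\pi}-o(1)>0 .
\]
For the half-line system the terms $o(1)$ are absent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
The Jacobian of \eqref{BE} is $\xi'(\la_j)\delta_{jk}+K(\la_j-\la_k)$. For $\eta\le\frac12$ it is a positive diagonal matrix plus a weighted graph Laplacian. It is then positive definite everywhere, which gives uniqueness \cite{YY}. For $\eta>\frac12$ it is positive definite at regular solutions, because $\hat K>0$. In this case two regular solutions satisfy $(n_1-n_2)(\xi_1-\xi_2)\ge0$ by \eqref{floor}, while $\xi_1-\xi_2=-K*(n_1-n_2)$. Integration gives $n_1=n_2$.

At $\eta=\frac12$ the equations decouple and have a regular solution. Continue it in $\eta$ with $\alpha/\eta$ fixed. The set of $\eta$ reached is open by the implicit function theorem, and closed by Lemmas~\ref{apriori} and~\ref{reg}. Analyticity and symmetry follow. The Bethe vector is nonzero by \eqref{sp} with $\tilde\psi=\psi$. For $\alpha=0$ and $\eta=\frac12$ it is the free-fermion ground state of its sector. It remains the ground state along the path, since the lowest eigenvalue is simple by the Perron--Frobenius theorem \cite{YY}.
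\end{proof}

\subsection{The edges}

Let $E_j(p)=e^{2x_j(p)}$ be the eigenvalues of
\begin{equation}\label{ODE}
-\psi''(y)+(e^{2y}+p^2)\psi(y)=Ee^{2\eta y}\psi(y),\qquad y\in\R ,
\end{equation}
and let $Q_p$ be the spectral determinant defined in appendix~\ref{ode}.

\begin{prop}\label{edge}
For fixed $j$, $\la_j+\Lambda\to x_j(p_L)$ as $M\to\infty$.
\end{prop}

\begin{proof}
By Lemma~\ref{apriori}, every subsequence has a further subsequence converging to a solution of the half-line system that satisfies \eqref{floor}. By Lemma~\ref{odeBE}, the points $x_j(p_L)$ form such a solution. It remains to show that two such solutions $n_1,n_2$ coincide. This is clear for $\eta=\frac12$.

For $\eta>\frac12$ we have $(n_1-n_2)\,K*(n_1-n_2)\le0$ pointwise. Multiply by $e^{-2\delta x}$ and integrate. Since $(\log\hat K)'$ is bounded in a strip around $\R$, we have $\Re\hat K(\om+i\delta)>0$ for small $\delta$. Plancherel's formula gives $n_1=n_2$.

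For $\eta<\frac12$ we use a maximum principle, in the spirit of \cite{Av}. Here $K*\xi_0=-\xi_0$, so $\xi_i=|K|*n_i-p$. The differences $x^{(1)}_j-x_j^{(2)}$ tend to zero. If their maximum $\delta$ were positive and attained at $j$, then $n_1(\cdot+\delta)\ge n_2$. The $j$th equations would force equality, which is absurd. Exchanging the two solutions finishes the proof.
\end{proof}

We return to a pair of states, and write $p,\tp$ for their left parameters.

\begin{lemma}\label{weights}
For fixed $j$, the weight $w_j$ converges to
\begin{equation}\label{winf}
w_j(p,\tp)=\frac{e^{i\pi(p-\tp)}}{2\pi i}\lim_{x\to x_j(p)}\frac{\bigl(1+e^{-2\pi i\tilde\xi(x)}\bigr)\varphi(x+i\zeta)}{(x-x_j(p))\,\varphi(x)},\qquad \varphi(x)=\frac{Q_{\tp}(e^{2x})}{Q_p(e^{2x})},
\end{equation}
where $\tilde\xi$ is the half-line counting function with parameter $\tp$. In a rectangle $|\Re\la|\le\Lambda-C$, $|\Im\la|\le c$, the function $\rho$ is holomorphic and
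\begin{equation}\label{rho}
|\rho(\la)-1|\le Ce^{(|\Re\la|-\Lambda)/\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Up to a constant,
\[
e^{(\tilde N-N)\la}\phi_0(\la)=\exp\int(n-\tilde n)(\mu)\bigl(\coth(\mu-\la)-1\bigr)d\mu .
\]
Since $n-\tilde n$ is bounded, Proposition~\ref{edge} and \eqref{Qrep} show that this converges to a multiple of $\varphi$. The counting functions converge in a strip. Inserting $\tilde\tau\tilde Q=a\tilde Q^+(1+e^{-2\pi i\tilde\xi})$ in \eqref{w} gives \eqref{winf}.

For $\Im\la>0$ small,
\begin{equation}\label{rhorep}
\rho=e^{i\pi\beta}\frac{\phi_0^-}{\phi_0}\cdot\frac{1+e^{2\pi i\tilde\xi}}{1+e^{2\pi i\xi}},\qquad
e^{i\pi\beta}\frac{\phi_0^-}{\phi_0}(\la)=\exp\int\frac{(\tilde u-u)(\mu)\,d\mu}{\nu\sinh\frac{\la-\mu}\nu} .
\end{equation}
To check the second formula, take logarithmic derivatives. By \eqref{NL}, $d(\tilde n-n)=-(1-R*)\,d(\tilde u-u)$, and $(1-R*)p_0'=1/(\nu\cosh(\la/\nu))$. The constant is fixed at $\la\to-\infty$, where both sides tend to $e^{i\pi(\tp-p)}$.

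In the rectangle, $\Re\xi'\ge c\,\xi_0'(\Re\la)$. Hence $1+e^{2\pi i\xi}$ vanishes there only at the roots, and simply, so $\tau$ has no zeros. In the bulk, $u$ is the sawtooth function of $\xi$, and $\xi''/\xi'$, $\xi'''/\xi'$ are bounded. Two integrations by parts show that the bulk part of the integral in \eqref{rhorep} has local contributions $O(e^{2(|\mu|-\Lambda)/\nu})$, weighted by $e^{-|\la-\mu|/\nu}$. The region $|\mu|\ge\Lambda-C$ contributes $O(e^{(|\Re\la|-\Lambda)/\nu})$. This proves \eqref{rho} on $\Im\la=c$, where $e^{2\pi i\xi}$ and $e^{2\pi i\tilde\xi}$ are negligible. Conjugation gives it on $\Im\la=-c$. On the vertical sides, chosen away from the limiting roots, $\rho$ converges and so is bounded. Now apply the maximum principle to $(\rho-1)/\cosh(\la/\nu)$.
\end{proof}

Fix $j_0$ large, and call the first and last $j_0$ roots \emph{exceptional}. For the other roots, $w_j\asymp\min(j,N+1-j)$. In the bulk, $m-d\la=(\rho^{-1}-1)d\la-du/(\xi'\rho)$. Hence, for $g$ supported in a unit interval around a point $\la_0$ with $|\la_0|\le\Lambda-C$,
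\begin{equation}\label{weak}
\Bigl|\int g\,(m-d\la)\Bigr|\le Ce^{(|\la_0|-\Lambda)/\nu}\int\bigl(|g|+|g'|\bigr)d\la .
\end{equation}

\section{Thermodynamic limit of the determinants\label{dets}}

For $\Re x>-1-\eta$ define the double Gamma type function
\begin{equation}\label{G}
\cG(x)=\exp\left\{-\int_0^\infty\frac{d\om}\om\left(\frac{e^{-x\om}-1+x\om}{4\sinh\om\,\sinh\eta\om}-\frac{x^2}{8\eta}e^{-2\om}\right)\right\}.
\end{equation}
Malmst\'en's integral for $\log\Ga$ gives, with nonzero constants $C_1,C_2$,
\begin{equation}\label{Gshift}
\frac{\cG(x+\eta)}{\cG(x-\eta)}=C_1\Ga\Bigl(\frac{1+x}2\Bigr),\qquad
\frac{\cG(x+\nu)}{\cG(x-\nu)}=C_2\,\eta^{x/2\eta}\,\frac{\Ga(1+\frac x{2\eta})}{\Ga(1+\frac x2)} .
\end{equation}
Thus $\cG$ is entire. Its zeros are real, and the largest one is a simple zero at $-1-\eta$. The same integral gives
\begin{equation}\label{Eshift}
\frac{\cE(s+\eta)}{\cE(s-\eta)}=\frac{\Ga(1-s)\Ga(1+\frac s{2\nu})\Ga(\frac12-\frac s{2\nu})}{\Ga(1+s)\Ga(1-\frac s{2\nu})\Ga(\frac12+\frac s{2\nu})},\qquad
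\frac{\cE(s+\nu)}{\cE(s-\nu)}=\eta^{-2s/\eta}\,\frac{\Ga(1+s)\Ga(1-\frac s\eta)}{\Ga(1-s)\Ga(1+\frac s\eta)} .
\end{equation}
Let $c$ run over the four numbers $p_L\pm\tp_L$, $p_R\pm\tp_R$, and put
\begin{equation}\label{Om}
\Om_{\la\mu}(s)=\cE(s)\prod_c\cG(c+s)\,\cG(c-s).
\end{equation}

\begin{thm}\label{detthm}
For any two states there are nonzero numbers $c_{\la\mu}$, depending on $M$ but not on $s$, such that
\[
c_{\la\mu}^{-1}\,\ve^{-s^2/2\eta}\,\cD_{\la\mu}(s)\longrightarrow\Om_{\la\mu}(s)
\]
locally uniformly in $|\Re s|<1$. Moreover $c_{\la\mu}c_{\mu\la}/(c_{\la\la}c_{\mu\mu})\to1$.
\end{thm}

In this section we use the variable $x=\la+\Lambda$ and put $\ell=2\Lambda$. We omit the indices $\la\mu$. When the limiting weights are nonzero, $m_L$ denotes the limit of $m$ at the left edge, and $m_R$ its limit at the right edge after reflection.

\subsection{Existence of the limit}

\begin{lemma}\label{limit}
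There are numbers $c_M>0$ such that $c_M^{-1}\ve^{-s^2/2\eta}\cD(s)$ converges locally uniformly in $|\Re s|<1$. The limit $\Om_\infty$ is even, holomorphic, not identically zero, and continuous in $(\eta,\alpha,\tilde\alpha)$. If the limiting weights are nonzero and $\Om_\infty(s)\ne0$, then the equations
\begin{equation}\label{hom}
g+k_{\pm s}*(gm_L)=0,\qquad g+k_{\pm s}*(gm_R)=0
\end{equation}
have no nonzero solution for which $gm_L$, respectively $gm_R$, is a finite measure.
\end{lemma}

\begin{proof}
We use the following standard facts \cite[chapters 9, 10]{BS}. Let $k$ be a Schwartz function such that $1+\hat k$ has no zeros and has winding number zero. Then the operators $1+k*$ on $L^2[0,\ell]$ are invertible for large $\ell$ and for $\ell=\infty$, and their inverses converge strongly. Their determinants are asymptotic to $C(k)\exp\bigl(\frac\ell{2\pi}\int\log(1+\hat k)\bigr)$, where $C(k)\neq0$ is continuous in $k$. The convergence is locally uniform in $k$.

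Here
\begin{equation}\label{symbol}
1+\hat k_s(\om)=\frac{2\cosh\frac\pi2(\eta\om+is)\,\cosh\frac\pi2(\nu\om-is)}{\cosh\frac\pi2\om}.
\end{equation}
For $|\Re s|<1$ each factor has positive real part, so these facts apply. The $s$-derivative of $\frac1{2\pi}\int\log(1+\hat k_s)$ is $-s/(2\eta\nu)$. The exponential factor is therefore $(\ve/2)^{s^2/2\eta}$ times its value at $s=0$. Let $c_M$ be that value multiplied by the product of the non-exceptional weights.

Suppose first that the limiting weights are nonzero. For a measure $\sigma$ define $T_\sigma g=k_s*(g\sigma)$ on $H^1(\R)$. Then $\cD=\prod w_j\cdot\det(1+T_m)$. If $\sigma$ is supported in a unit interval, a Fourier expansion of $k_s(x-x')$ in $x'$ gives the trace norm bound $\|T_\sigma\|_1\le C\|\sigma\|_{H^{-1}}$.

Let $T_0$ correspond to Lebesgue measure on $[0,\ell]$. Split $m-1_{[0,\ell]}dx=\sigma_L+\sigma_R$ by a smooth cutoff at $x=\Lambda$. By section~\ref{roots}, and in particular \eqref{weak}, $T_{\sigma_L}$ converges in trace norm. The facts above show that $(1+T_0)^{-1}$ converges strongly on $H^1$. Hence $X=(1+T_0)^{-1}T_{\sigma_L}$ converges in trace norm. So does $Y=(1+T_0)^{-1}T_{\sigma_R}$ after translation by $\ell$. These translations tend weakly to zero, so $\|XY\|_1\to0$. Consequently
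\[
\frac{\det(1+T_m)}{\det(1+T_0)}=\det(1+X+Y)\longrightarrow\det(1+X_\infty)\det(1+Y_\infty).
\]
The two factors vanish exactly when the corresponding half-line operators have a kernel in $H^1$. Together with the evenness of $\cD$, this proves the statement on \eqref{hom}.

In general, $\cD$ is affine in each exceptional weight. It is thus a combination, with convergent coefficients, of determinants whose exceptional weights are $1$ or $2$. This proves the convergence in all cases. Continuity in the parameters follows from the continuity of the half-line data and the uniformity of \eqref{weak}.

Finally, for imaginary $s$ we have $\hat k_s>0$. If all weights are positive, \eqref{hom} then has no nonzero solution in $H^1$, so the limit does not vanish. Lemma~\ref{large}(i) transfers this to arbitrary exceptional weights when $|\Im s|$ is large.
\end{proof}

\subsection{Solution of the linear problem}

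Put
\begin{equation}\label{J}
J(t;p,\tp)=2^{t-2}\,\Ga(1-t)\prod_{c=p\pm\tp}\frac{\Ga(\frac{c+t}2)}{\Ga(1+\frac{c-t}2)},
\end{equation}
and define
\begin{equation}\label{Jinf}
\begin{aligned}
\kappa(t)&=-t/\eta,& J^\infty(t)&=\eta^{t/\eta-2}J(t/\eta;p/\eta,\tp/\eta)&&\text{for }|t|<\eta,\\
\kappa(t)&=(t-1)/\nu,& J^\infty(t)&=\frac{\Ga(\frac{t-\eta}{2\nu})\Ga(\frac{1-t}{2\nu})}{4\nu\sqrt\pi}&&\text{for }|t-1|<\nu .
\end{aligned}
\end{equation}
Indices $L,R$ indicate the edge whose parameters are used. Lemma~\ref{odeLP} constructs a solution $f_t$ of the first equation in \eqref{LP}, with $m$ replaced by the limiting measure of an edge. For $t\neq\eta$ outside a countable set it satisfies
\begin{equation}\label{ft}
f_t(-\infty)=-\frac{\sin\pi t}\pi J(t),\qquad f_t(x)\sim\frac{\sin\frac\pi2\kappa(t)}\pi\,J^\infty(t)\,e^{\kappa(t)x}\quad(x\to+\infty).
\end{equation}

\begin{lemma}\label{match}
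Let $0<t<1$. Suppose that the limiting weights are nonzero and that $\Om_\infty(\nu-t)\ne0$. Let $f$ solve \eqref{LP} with $f(-\infty)=1$. Then $f$ and $f'$ are uniformly bounded. They converge locally uniformly to the unique bounded solution for $m_L$ with the same normalization, and to its derivative. For $t$ outside a countable set,
\begin{equation}\label{fend}
f(+\infty)\sim e^{\kappa(t)\ell}\,\frac{J^\infty_L(t)}{J_L(t)}\,\frac{J_R(t^*)}{J_R^\infty(t^*)},
\end{equation}
where $t^*=-t$ if $t<\eta$, and $t^*=2-t$ if $t>\eta$.
\end{lemma}

\begin{proof}
Differentiating \eqref{LP} gives $f'+(e^xk_{\nu-t})'*(fm)=0$, with a kernel that is $O(e^{-2|x|})$. The Laplace symbol of the corresponding equation for Lebesgue measure is $z\Sigma(z)$, where
\[
\Sigma(z)=\frac{2\sin\frac\pi2(\eta z+t)\,\cos\frac\pi2(\nu z-t)}{\sin\frac\pi2z}.
\]
For $t\ne\eta$ the only zero in $|\Re z|\le1$ is the simple zero $\kappa=\kappa(t)\in(-1,0)$. For $t=\eta$ it is a double zero at $-1$, and we then put $\kappa=-\frac12$. Let $G$ be the inverse Laplace transform of $1/\Sigma-1$ along $i\R$. Shifting the contour gives
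\begin{equation}\label{green}
G(x)=O(e^{(1+\delta)x})\quad(x<0),\qquad G(x)=c_0e^{\kappa x}+O(e^{(\kappa-\delta)x})\quad(x>0),
\end{equation}
and similarly for the derivatives. Here $c_0=0$ if $t=\eta$. Since $z\Sigma(z)\ne0$ on $i\R$, the bounded function $f$ satisfies
\begin{equation}\label{fG}
f=G*(f\bar m),\qquad \bar m=m-dx .
\end{equation}

Let $W(x)=e^{\kappa x}$ on $[0,\ell]$, extended by constants outside this interval. Rescale $f$ so that $\sup(|f|+|f'|)/W=1$. We have $|G(x-x')|W(x')\le CW(x)$. By \eqref{weak}, the part of \eqref{fG} coming from $[x_*,\ell-x_*]$ thus has norm $O(e^{-x_*/\nu})$. Hence, for a fixed large $x_*$, the supremum of $(|f|+|f'|)/W$ outside this interval is bounded below.

Along a subsequence, $f\to f_L$ and $e^{-\kappa\ell}f(\ell+\cdot)\to f_R$ in $C^1$. The convergence is uniform on $(-\infty,x_*]$ and $[-x_*,\infty)$ respectively, because $f'$ decays exponentially beyond the edges. So $f_L$ and $f_R$ are not both zero. They solve the first and the second equation \eqref{LP}, respectively, for the limiting measures. Let $\bar m_L,\bar m_R$ be the limits of $\bar m$ at the two edges, without reflection. Dominated convergence in \eqref{fG} gives
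\begin{equation}\label{twoedges}
f_L=G*(f_L\bar m_L),\qquad f_R=a_0e^{\kappa x}+G*(f_R\bar m_R),\qquad a_0=c_0\int e^{-\kappa x}f_L\,\bar m_L .
\end{equation}
In particular $e^{-\kappa x}f_L\to a_0$ at $+\infty$, and $e^{-\kappa x}f_R\to a_0$ at $-\infty$.

Suppose $f_L(-\infty)=0$. Then $e^{-x}f_L$ solves \eqref{hom} with $s=\nu-t$, so $f_L=0$ and $a_0=0$. By \eqref{weak}, two iterations of the equation for $f_R$ now give $f_R=O(e^{(1+\delta)x})$ at $-\infty$, after decreasing $\delta$ if necessary. Thus $f_R$ also solves the first equation \eqref{LP}, with zero right-hand side. After reflection, $e^{-x}f_R$ solves \eqref{hom}, so $f_R=0$. This is a contradiction.

Hence $f_L(-\infty)\ne0$. This proves the uniform bound. Uniqueness of the limit, and so convergence, follows again from \eqref{hom}.

For $t$ outside a countable set, $\Om_\infty$ is also nonzero at $\nu+t$ reduced modulo $2$, and \eqref{ft} holds with nonzero coefficients at $t$ and $t^*$. The function $f_R(-x)$ solves the problem for $m_R$ with parameter $t^*$, and grows like $e^{|\kappa|x}$ with $|\kappa|<1$. By \eqref{hom} it is a multiple of $f_{t^*}$, just as $f_L$ is a multiple of $f_t$. Now $\kappa(t^*)=-\kappa(t)$ and $\sin\pi t^*=-\sin\pi t$. Equating the two expressions for $a_0$ given by \eqref{ft} yields \eqref{fend}.
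\end{proof}

\subsection{Proof of Theorem~\ref{detthm}}

Suppose first that $\nu$ is irrational and that the limiting weights are nonzero. Insert \eqref{fend} in \eqref{rank1}, with $t=s$ for $0<s<\eta$, and with $t=1-s$ for $0<s<\nu$. Using \eqref{J}, \eqref{Jinf} and $e^{-\Lambda/\nu}=\ve/2$, we obtain respectively
\begin{align}
\frac{\Om_\infty(s+\nu)}{\Om_\infty(s-\nu)}&=\eta^{2s/\eta}\,\frac{\Ga(1+s)\Ga(1-\frac s\eta)}{\Ga(1-s)\Ga(1+\frac s\eta)}
\prod_c\frac{\Ga(1+\frac{c+s}{2\eta})\Ga(1+\frac{c-s}2)}{\Ga(1+\frac{c-s}{2\eta})\Ga(1+\frac{c+s}2)},\label{F1}\\
\frac{\Om_\infty(s+\eta)}{\Om_\infty(s-\eta)}&=\frac{\Ga(1-s)\Ga(1+\frac s{2\nu})\Ga(\frac12-\frac s{2\nu})}{\Ga(1+s)\Ga(1-\frac s{2\nu})\Ga(\frac12+\frac s{2\nu})}
\prod_c\frac{\Ga(\frac{1+c+s}2)}{\Ga(\frac{1+c-s}2)} .\label{F2}
\end{align}
By analytic continuation these hold for $|s|<\eta$ and $|s|<\nu$ respectively. By \eqref{Gshift} and \eqref{Eshift}, $\Om$ satisfies the same two equations.

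The meromorphic function $\Om_\infty/\Om$ is therefore invariant under $s\mapsto s+2\nu$ on $(-1,1-2\nu)$, and under $s\mapsto s+2\nu-2$ on $(1-2\nu,1)$. These two maps together form an irrational rotation of $\R/2\mathbb Z$. Its orbits are dense, so $\Om_\infty/\Om$ is constant.

The parameters just considered are dense. Indeed, by Lemma~\ref{odeLP} the limiting weights are nonzero if $\tilde S=0$, and for all but countably many $\tilde\alpha$ if $\tilde S>0$. By the continuity in Lemma~\ref{limit}, $\Om_\infty$ is a multiple of $\Om$ for all parameters, and the multiple is nonzero. This proves the first assertion.

In the ratio $\Om_{\la\mu}\Om_{\mu\la}/(\Om_{\la\la}\Om_{\mu\mu})$, each edge contributes
\[
\prod_\pm\frac{\cG(p+\tp\pm s)^2}{\cG(2p\pm s)\,\cG(2\tp\pm s)}\cdot\frac{\cG(p-\tp\pm s)\,\cG(\tp-p\pm s)}{\cG(\pm s)^2}.
\]
Its logarithm is made of differences of second differences of $\log\cG$ with the same step. By \eqref{G}, the Riemann--Lebesgue lemma and \eqref{Gshift}, $(\log\cG)'''$ tends to zero at infinity in vertical strips. So the ratio tends to $1$ as $s\to\pm i\infty$. By Lemma~\ref{large}(ii), the same ratio of the determinants $\cD$ tends to $1$ when $M\to\infty$ first and then $s\to-i\infty$. This proves the second assertion.\qed

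\section{The scalar products $\cS^z$ and $\cS^+$\label{amp}}

We now prove Theorem~\ref{main}. We shall use the identity
\begin{equation}\label{Eid}
\cE(\eta-\nu)\,\frac{\Ga(\eta)}{\Ga(\nu)}=\frac{\cE(\nu)}{\cE(\eta)} .
\end{equation}
The logarithm of each side is $-\frac12\int_0^\infty\frac{d\om}\om\bigl(\frac{\sinh(\eta-\nu)\om}{\sinh\eta\om\cosh\nu\om}-\frac{\eta-\nu}\eta e^{-2\om}\bigr)$.

\subsection{The overlap and the form factor of $\sigma^z$}

We may assume $\beta>0$. Here $\tp_L=p_L+\beta$ and $\tp_R=p_R-\beta$. For $\beta<\eta$, apply Theorem~\ref{detthm} to \eqref{Sz}. All factors containing $p_L$ or $p_R$ cancel, and
\[
\ve^{-\beta^2/\eta}\cS^z\longrightarrow\frac{\cE(\nu+\beta)\cE(\nu-\beta)}{\cE(\nu)^2}\prod_\pm\frac{\cG(\pm\nu+2\beta)\,\cG(\pm\nu-2\beta)}{\cG(\pm\nu)^2}.
\]
By \eqref{E} and \eqref{G}, the logarithm of the right-hand side is
\[
\int_0^\infty\frac{d\om}\om\left(\frac{(\cosh2\nu\om-2\cosh^2\nu\om)\sinh^2\beta\om}{\sinh\om\,\sinh\eta\om\,\cosh\nu\om}+\frac{\beta^2}\eta e^{-2\om}\right)=-2\log\cE(\beta).
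\]
This proves (c) for $\beta<\eta$. In the same range, \eqref{Theta} and \eqref{F1} give
\begin{equation}\label{Thlim}
\Theta\sim(\eta\ve^\nu)^{2\beta/\eta}\,\frac{g(\tp_L)\,g(p_R)}{g(p_L)\,g(\tp_R)},\qquad g(p)=\frac{\Ga(1+p/\eta)}{\Ga(1+p)} .
\end{equation}
Both sides are multiplicative under subdivision of $[\alpha,\tilde\alpha]$, so \eqref{Thlim} holds for every admissible $\beta$. By \eqref{Theta},
\begin{equation}\label{Sz2}
\cS^z=\Theta\,\frac{\cD_{\la\mu}(\nu-\beta)\,\cD_{\mu\la}(\nu-\beta)}{\cD_{\la\la}(\nu)\,\cD_{\mu\mu}(\nu)} .
\end{equation}
Theorem~\ref{detthm} applies to this expression for all $\beta\le1$. It gives a limit of $\ve^{-\beta^2/\eta}\cS^z$ that is analytic in $\beta$. This limit equals $\cE(\beta)^{-2}$ for small $\beta$, hence for all $\beta<1$. This proves (c).

For (b), take $\alpha=0$. The squared form factor equals
\[
\frac{2}{\pi^2}\sin^2\Bigl(\frac{\pi N}M\Bigr)\,\partial_\beta^2\cS^z\big|_{\beta=1},
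\]
see \cite[section 4]{KKMST09}. At $\beta=1$ we have $\Theta\ne1$ for large $M$. Periodicity and \eqref{Theta} then show that both determinants in the numerator of \eqref{Sz2} vanish. Let $\cD$ be either of them, and let $\cD'$ be its derivative in $s$. Differentiating \eqref{Theta} at $\beta=1$ gives
\[
\frac d{d\beta}\cD(\nu-\beta)=\frac{2\,\cD'(\nu-1)}{\Theta-1},
\qquad\text{so}\qquad
\frac12\partial_\beta^2\cS^z=\frac{4\Theta}{(1-\Theta)^2}\,\frac{\cD'_{\la\mu}(\nu-1)\,\cD'_{\mu\la}(\nu-1)}{\cD_{\la\la}(\nu)\,\cD_{\mu\mu}(\nu)} .
\]
The convergence in Theorem~\ref{detthm} may be differentiated in $s$. No logarithm of $\ve$ appears, because $\cD(\nu-1)=0$.

In each of $\Om_{\la\mu}$ and $\Om_{\mu\la}$, the only factor vanishing at $s=\nu-1$, $\beta=1$ is $\cG(s-\beta)$. Along $s=\nu-\beta$ its derivative is $-2$ times its derivative in $s$. Since $\Theta\to0$, comparison with the limit of \eqref{Sz2} yields
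\[
\tfrac12\,\ve^{-1/\eta}\,\partial_\beta^2\cS^z\big|_{\beta=1}\longrightarrow\lim_{\beta\uparrow1}\frac1{(1-\beta)^2\cE(\beta)^2}=\frac{\cE(\eta)^2}{\cE(\nu)^2}.
\]
The last equality follows from the first relation \eqref{Eshift} as $s\uparrow\nu$, and from \eqref{Eid}. As $N/M\to\frac12$, this proves (b).

\subsection{The form factor of $\sigma^+$}

Both edges now have $p=\eta(S+1)$ and $\tp=\eta S$. Since $\tp\le p$, the limiting weights are nonzero. Also $\Om_{\la\mu}(\nu-\eta)\ne0$. Thus Proposition~\ref{rep}(ii) applies for large $M$, and Lemma~\ref{match} applies with $t=\eta$. With the normalization $c=1$, it shows that $f$ and $f'$ are bounded and that $f\to f_\eta/J(\eta;p,\tp)$.

Write \eqref{Psi} at $\la_0=0$ in the variable $x$. By \eqref{weak} and the decay of $1-\tanh$, a unit interval around $x>0$ contributes $O(e^{(1-1/\nu)x})$ to $e^\Lambda\Psi(0)$. Dominated convergence and \eqref{flux} give
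\[
e^\Lambda\Psi(0)\longrightarrow\frac{\pi}{2\nu J(\eta;p,\tp)},\qquad
J(\eta;p,\tp)=\frac{2^{\eta-2}\pi}{\sin\zeta}\,\frac{\Ga(p)}{\Ga(1+\tp)} .
\]
That is,
\begin{equation}\label{Psilim}
\Psi(0)\sim\frac{\sin\zeta}\nu\,\frac{\Ga(1+\tp)}{\Ga(p)}\,\ve^\nu .
\end{equation}
By Theorem~\ref{detthm} and \eqref{Gshift}, each edge contributes to the ratio of determinants in \eqref{S+} the factor
\[
\frac{\cG(2\tp+\nu)\,\cG(2p-\nu)}{\cG(2p+\nu)\,\cG(2\tp-\nu)}\cdot\frac{\cG(2\eta-\nu)\,\cG(\nu-2\eta)}{\cG(\nu)\,\cG(-\nu)}=\frac{\Ga(p)}{\Ga(1+\tp)}\cdot\frac{\Ga(\eta)}{\Ga(\nu)} .
\]
The remaining factor is $\ve^{\eta-2\nu}\cE(\eta-\nu)^2/\cE(\nu)^2$. The dependence on $S$ cancels against \eqref{Psilim}, and \eqref{Eid} gives
\[
\cS^+\sim\frac{\ve^\eta}{4\nu^2\,\cE(\eta)^2}=\frac A2\Bigl(\frac{2\pi}M\Bigr)^\eta .
\]
This proves (a).\qed

\section*{Conclusion}

At zero field, the leading critical form factors of the massless chain obey the predicted power laws, with the amplitudes of \cite{LZ,Luk,LT}. One consequence of part (a) is obtained by keeping a single term in the spectral sum. In the ground state,
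\[
\frac1M\sum_{m=1}^M(-1)^m\langle\sigma^-_1\sigma^+_{m+1}\rangle\ge\Bigl(\frac A2+o(1)\Bigr)\Bigl(\frac{2\pi}M\Bigr)^\eta .
\]

Several questions are not settled here. We have not summed the form factors, so we do not prove the long-distance asymptotics of the two-point functions. We work at fixed $S$ and do not show that the limits $h\to0$ and $M\to\infty$ commute. We give no rate of convergence. The form factor of $\sigma^z$ for $S<1/\eta$ is not covered; for $S=0$ the Umklapp states have non-real roots. Higher harmonics and holes in the bulk are not treated either.

\appendix

\section{The differential equation\label{ode}}

\subsection{Solutions and estimates}

Write \eqref{ODE} as $\psi''=(U+p^2)\psi$, with $U=e^{2y}-Ee^{2\eta y}$, and let $W(\chi,\psi)=\chi\psi'-\chi'\psi$. Let $\psi_p\sim e^{py}$ be the solution given at $-\infty$ by a power series in $e^{2y}$ and $Ee^{2\eta y}$. It is entire in $E$, and $\psi_p(y\pm i\pi,Ee^{\pm2i\zeta})=e^{\pm i\pi p}\psi_p(y,E)$.

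For $E\notin(0,\infty)$ let $\chi_p$ be the solution with
\[
\chi_p\sim U^{-1/4}e^{-z}\quad(y\to+\infty),\qquad z=\int_{-\infty}^y\sqrt U ,
\]
and put $Q_p=W(\chi_p,\psi_p)$. We write $E=e^{2x}=-\gamma^2$, with $\Re\gamma>0$ off the cut. The eigenvalue problem is self-adjoint, with weight $e^{2\eta y}$ and discrete spectrum. Its eigenvalues are positive, simple, increasing in $p$, and continuous in $(\eta,p)$. In particular $Q_p\neq0$ off the cut. At $E=0$ the solutions are multiples of the Bessel functions $\mathrm I_p(e^y)$ and $\mathrm K_p(e^y)$.

We use the Liouville--Green theorem \cite[chapter 6]{Olv}. Along a path on which $\Re z$ increases, the relative error in the above approximation of $\chi_p$ is bounded in terms of
\[
\int_y^\infty\bigl(|U^{-1/4}(U^{-1/4})''|+p^2|U|^{-1/2}\bigr)|dy| .
\]
It has the following consequences. A tilde refers to the parameter $\tp$.

\smallskip\noindent\emph{Fixed $E$.} The approximation holds as $\Re y\to+\infty$ in $|\Im y|\le\pi$, with relative error $O(e^{-\Re y})$.

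\smallskip\noindent\emph{Large $E$ in a closed sector avoiding the cut.} On the real line, $\Re\sqrt U\asymp|U|^{1/2}\asymp|z|$, so the relative error is $O(1/|z|)$ for $|z|\ge1$. In the variable $y'=y+\eta^{-1}\log|\gamma|$, the term $e^{2y}$ of $U$ tends to zero. Hence, locally uniformly in $y'$,
\[
\chi_p\to\sqrt{\frac2{\pi\eta}}\,\mathrm K_{p/\eta}(z),\qquad \gamma^{p/\eta}\psi_p\to\Ga(1+p/\eta)(2\eta)^{p/\eta}\,\mathrm I_{p/\eta}(z).
\]
It follows that
\begin{equation}\label{Qas}
Q_p\sim C\gamma^{-p/\eta},\qquad C>0 .
\end{equation}
The function $\mathsf g=\tilde\chi\psi_p/Q_p$ tends to $\eta^{-1}\mathrm K_{\tp/\eta}(z)\mathrm I_{p/\eta}(z)$. For $y'\le0$ it is $O\bigl((1+|y'|)e^{(p-\tp)y'}\bigr)$. Integrating $(\psi_p/\chi_p)'=Q_p\chi_p^{-2}$ gives
\begin{equation}\label{gas1}
\mathsf g=\frac1{2\sqrt U}\bigl(1+O(1/|z|)\bigr),\qquad y'\ge0 .
\end{equation}

\smallskip\noindent\emph{All $E$, up to the cut.} Use the approximation for $e^{2\nu y}\ge2|E|+2$, the series for $y'\le0$, and Gronwall's inequality in between. This bounds $Q_p$, and the integral in \eqref{phit} below, by $\exp C(1+|E|)^C$.

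\smallskip
Now let $E>0$, and let $y_0$ be the real zero of $U$. A Beta integral gives $\int_{-\infty}^{y_0}\sqrt{-U}=\pi be^{x/\nu}=\pi\xi_0$. Put $z_0=\int_{y_0}^y\sqrt U$, and let $\chi_0\sim U^{-1/4}e^{-z_0}$ be the real decaying solution. Then
\begin{equation}\label{bv}
\chi_p(y,E\pm i0)=e^{\pm i\pi\xi_0}\chi_0 .
\end{equation}
The functions $\chi_\pm(y)=e^{\pm i\pi\xi_0}\chi_p(y\pm i\pi,Ee^{\pm2i\zeta})$ solve the same equation. Since $U$ has no zero in $0<|\Im y|\le\pi$, the integral defining $z$ can be moved to the real axis. We find
\begin{equation}\label{chipm}
\chi_\pm\sim\mp iU^{-1/4}e^{z_0}\quad(0\le\mp\Im y\le\pi),\qquad W(\chi_\pm,\chi_0)=\pm2i .
\end{equation}
Therefore $\chi_++\chi_-=T_p(E)\chi_0$, with a coefficient $T_p(E)$ that is entire in $p$. Also
\begin{equation}\label{Wpm}
W(\chi_\pm,\psi_p)=e^{\pm i\pi(\xi_0-p)}Q_p(Ee^{\pm2i\zeta}).
\end{equation}

\subsection{The Bethe equations}

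\begin{lemma}\label{odeBE}
The points $x_j(p)$ form a regular solution of the half-line system. For $0<|\Im x|<\pi$,
\begin{equation}\label{Qrep}
Q_p(e^{2x})=Q_p(0)\exp\int(\xi_0-n)(x')\bigl(\coth(x'-x)-1\bigr)dx' .
\end{equation}
\end{lemma}

\begin{proof}
Put $\xi(x)=\xi_0(x)-p+\pi^{-1}\arg Q_p(e^{2x+2i\zeta})$, where the argument vanishes on the negative axis. At an eigenvalue, $\psi_p=c_j\chi_0$ with $c_j$ real and nonzero. By \eqref{chipm} and \eqref{Wpm},
\begin{equation}\label{cj}
e^{i\pi(\xi_0-p)}Q_p(E_je^{2i\zeta})=2ic_j ,
\end{equation}
so $\xi(x_j)\in\mathbb Z+\frac12$. At $\eta=\frac12$ the equation is Morse's, with $E_j=2j-1+2p$ and $\xi=E/2-p$. By continuity in $\eta$, $\xi(x_j)=j-\frac12$ in general. By \eqref{Qas}, $\xi-\xi_0$ is bounded, and hence so is $n-\xi_0$.

By \eqref{bv}, the two sides of \eqref{Qrep} have the same argument modulo $\pi$ on the cut, and they have the same zeros. Their ratio thus extends to an entire function of $E$ without zeros. It has finite order. Indeed, $Q_p$ obeys the crude bound above, and the exponent in \eqref{Qrep} is $O(|E|^C)$ on circles passing between the zeros. On the negative axis the logarithm of the ratio is $O(\log|E|)$. So the ratio is constant, and it equals $1$ at $E=0$. Taking the argument of \eqref{Qrep} at $x+i\zeta$ gives \eqref{NL}.

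Regularity is automatic for $\eta\le\frac12$. For $\eta\ge\frac12$, Lemma~\ref{apriori} shows, locally uniformly in $\eta$, that $\xi'>0$ for $x\ge C$. Also $\xi<\frac12$ for $x\le-C$. The set of $\eta$ for which the solution is regular is therefore open. It is closed by Lemma~\ref{reg}.
\end{proof}

\subsection{The linear problem}

\begin{lemma}\label{odeLP}
The weights $w_j(p,\tp)$ are all nonzero if $\tp\le p$, and also if $\tp$ lies outside a countable set depending on $p$ and $\eta$. Suppose that they are nonzero, and let $m=\sum_j\delta_{x_j}/w_j$. For $t\in(-\eta,2-\eta)$ outside a countable set, the first equation \eqref{LP} has a solution $f_t$ satisfying \eqref{ft}. If $\tp\le p$, it has for $t=\eta$ a bounded solution with $f_\eta(-\infty)=-J(\eta)\sin(\pi\eta)/\pi$ and
\begin{equation}\label{flux}
\int e^xf_\eta\,(m-dx)=\frac\pi4 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The weights.} Put $P_p=W(\chi_0,\psi_p)$. By \eqref{Wpm},
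\[
T_{\tp}P_{\tp}=e^{i\pi(\xi_0-\tp)}Q_{\tp}(Ee^{2i\zeta})\bigl(1+e^{-2\pi i\tilde\xi}\bigr).
\]
Together with \eqref{cj}, this turns \eqref{winf} into
\begin{equation}\label{wT}
w_j=-\frac{T_{\tp}(E_j)\,\partial_xP_p(E_j)}{4\pi c_j}.
\end{equation}
This is entire in $\tp$, and equals $\xi'(x_j)>0$ at $\tp=p$. If $\tp\le p$, then $x_j(p)\ge x_1(\tp)$. Regularity of $\tilde\xi$ shows that $T_{\tp}$ has no zero in this range. This proves the first statement.

\smallskip\noindent\emph{Definition of the solution.} Set
\begin{equation}\label{phit}
\phi_t(x)=\frac1{Q_p}\int_\R e^{ty}\,\tilde\chi\,\psi_p\,dy=\int_\R e^{ty}\mathsf g\,dy,\qquad E=e^{2x}.
\end{equation}
The integral converges for $\tp-p<t<1$. Otherwise, the integrals over the two half-lines are continued in $t$ separately.

At $+\infty$, for $t<2-\eta$, the continuation amounts to subtracting $\frac12e^{-y}$ from $\mathsf g$. At $-\infty$, consider the vector $X$ of the four products of $\tilde\chi$ or $\tilde\chi'$ with $\psi_p$ or $\psi_p'$. It satisfies $X'=(\mathsf M_0+U\mathsf M_1)X$ with constant matrices. Thus $\hat X(t)=\int_{-\infty}^{y_1}e^{ty}X\,dy$ obeys
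\[
(t+\mathsf M_0)\hat X(t)=e^{ty_1}X(y_1)-\mathsf M_1\bigl(\hat X(t+2)-E\hat X(t+2\eta)\bigr).
\]
This recursion gives the continuation outside a discrete set of $t$. Used with the cut point $y'=0$, it also shows that the bounds and the large-$E$ limits stated above persist under continuation.

By \eqref{bv}, $\phi_t$ is a meromorphic function of $E$ with at most simple poles at the $E_j$. It has finite order. Its value at $E=0$ is the Weber--Schafheitlin integral \cite[6.576]{GR}
\[
\int_0^\infty v^{t-1}\mathrm K_{\tp}(v)\,\mathrm I_p(v)\,dv=J(t;p,\tp).
\]

\smallskip\noindent\emph{The equations at the poles.} At $E=E_j$, formulas \eqref{chipm} and \eqref{Wpm} give
\[
e^{\mp i\pi t}\phi_t(x_j\pm i\zeta)=\pm\frac1{2i}\int_{\Im y=\mp\pi}e^{ty}\chi_0\,\tilde\chi_\pm\,dy .
\]
In the relevant half-strip, $\chi_0\tilde\chi_\pm=\mp ie^{-y}\bigl(1+O(|e^{-2\nu y}|+|e^{-y}|)\bigr)$. So both contours can be moved to $\R$; Cauchy's theorem applies to each continued half separately. Define $f_t$ from $\phi_t$ as in \eqref{phi}. Then
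\[
f_t(x_j)=-\frac{T_{\tp}(E_j)}{4\pi}\int e^{ty}\chi_0\tilde\chi_0\,dy .
\]
The residue of $\phi_t$ at $x_j$ is $r_j=c_j\int e^{ty}\chi_0\tilde\chi_0\,dy\big/\partial_xP_p(E_j)$. By \eqref{wT}, $w_jr_j=f_t(x_j)$.

\smallskip\noindent\emph{Behavior at infinity.} Let $\gamma\to\infty$ in a closed subsector. For $t<\eta$, \eqref{gas1} allows dominated convergence in the variable $y'$. The limit is a second Weber--Schafheitlin integral, and
\begin{equation}\label{phias}
\phi_t\sim J^\infty(t)\,\gamma^{\kappa(t)} .
\end{equation}
For $t>\eta$, replace $\mathsf g$ by $1/(2\sqrt U)$. By \eqref{gas1} the error is $O\bigl((|\gamma|^{-t/\eta}+|\gamma|^{(t-2)/\nu})\log|\gamma|\bigr)$, which is of lower order. The main term is a Beta integral and gives \eqref{phias} again.

For $t=\eta$, make the same replacement on $y'>0$ only. This gives
\begin{equation}\label{philog}
\gamma\,\phi_\eta=\frac{\log\gamma}{2\eta\nu}+\mathrm{const}+o(1).
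\end{equation}
The constant does not depend on $\arg\gamma$, by Montel's theorem.

At $x\pm i\zeta$ we have $\gamma=e^{x\pm i\pi(\nu-1/2)}$. In both ranges of $t$, $\sin\pi(\kappa(\nu-\frac12)-t)=\sin\frac\pi2\kappa$. So \eqref{phias} implies \eqref{ft}.

\smallskip\noindent\emph{Partial fractions.} We now know that $r_j=O(e^{x_j}/j)$. Hence the series $\sum r_j(\coth(x-x_j)+1)$ converges, and is $O(|E|^{1/2})$ in closed sectors avoiding the cut. Its difference with $\phi_t$ is entire of finite order, and obeys the same bound. By the Phragm\'en--Lindel\"of principle the difference is constant. Thus $\phi_t$ has the form \eqref{phi} with $c=J(t)$, and $f_t$ solves \eqref{LP}.

Finally, apply \eqref{Psi} to $\phi_\eta$ term by term, and let $\la_0\to+\infty$. By \eqref{philog} the left side tends to $\pi/(2\nu)$. By \eqref{weak} the right side tends to $2/\nu$ times the integral in \eqref{flux}.
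\end{proof}

\section{The determinants at large imaginary $s$\label{gas}}

\begin{lemma}\label{large}
Let $e^{i\pi s}=e^\theta$, where $\theta\to+\infty$ and $M/\theta\to\infty$. Then:

\noindent{\rm(i)} replacing the exceptional weights by $1$ multiplies $\cD_{\la\mu}(s)$ by $1+o(1)$;

\noindent{\rm(ii)} $\cD_{\la\mu}(s)\cD_{\mu\la}(s)/\bigl(\cD_{\la\la}(s)\cD_{\mu\mu}(s)\bigr)\to1$.
\end{lemma}

\begin{proof}
Consider the roots of either state, with any positive weights $w_j\asymp\min(j,N+1-j)$. We have $k_s=e^\theta k^0+e^{-\theta}\overline{k^0}$, where $k^0(x)=i/(2\pi\sinh(x+i\zeta))$ is positive definite. Let $\mathsf A\ge0$ be the matrix $(w_jw_k)^{-1/2}k_s(x_j-x_k)$, and put
\[
g_j=\frac{\partial\log\cD}{\partial\log w_j}=[(1+\mathsf A)^{-1}]_{jj}\in(0,1).
\]

\smallskip\noindent\emph{A bound on unit intervals.} Let $\mathcal I$ index the roots in a unit interval. The Schur complement formula gives $[(1+\mathsf A)^{-1}]_{\mathcal{II}}\ge(1+\mathsf A_{\mathcal{II}})^{-1}$. The kernel is analytic in a strip and of size $e^\theta$, and $\sum_{\mathcal I}1/w_j\le C$. A Chebyshev expansion in one variable therefore writes $\mathsf A_{\mathcal{II}}$ as a matrix of rank at most $C\theta$ plus a matrix of trace norm at most $1$. Hence
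\begin{equation}\label{block}
\sum_{j\in\mathcal I}(1-g_j)\le C\theta .
\end{equation}
The same bound holds if the term $e^{-\theta}\overline{k^0}$ is dropped. By Schur's test, dropping it changes $\mathsf A$ by $O(e^{-\theta})$ in norm, and so changes each $g_j$ by $O(e^{-\theta})$. We drop it in the next two steps.

\smallskip\noindent\emph{A lattice gas.} Expand the determinant in principal minors and use Cauchy's formula. Then $g_j$ is the probability that $j\notin I$, where the random set $I$ has weight
\[
\prod_{j\in I}\frac{e^\theta}{2\pi w_j\sin\zeta}\prod_{j<k,\ j,k\in I}e^{-v(x_j-x_k)},\qquad v(x)=\log\Bigl(1+\frac{\sin^2\zeta}{\sinh^2x}\Bigr).
\]
Put $V_j=\sum_{k\in I\setminus\{j\}}v(x_j-x_k)$. Given the rest of $I$, the odds that $j\in I$ are
\begin{equation}\label{odds}
\frac{e^{\theta-V_j}}{2\pi w_j\sin\zeta}.
\end{equation}

Let $j\le\theta$. Near $x_j$ the spacing of the roots is at least $c/j$, so the roots within distance $1$ contribute at most $Cj$ to $V_j$. A unit interval at distance $r$ contains on average at most $C\min(\theta,je^{r/\nu})\le C\theta(j/\theta)^\nu e^r$ points of $I$, while $v(r)=O(e^{-2r})$. Thus the mean of $V_j$ is at most $C\theta(j/\theta)^\nu$. Markov's inequality for the event $V_j>\theta/2$, together with \eqref{odds}, gives
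\begin{equation}\label{hole}
g_j\le C(j/\theta)^\nu .
\end{equation}
In particular, the block of $(1+\mathsf A)^{-1}$ on the exceptional indices tends to zero. Changing the exceptional weights is a bounded diagonal perturbation on this block. This proves (i).

\smallskip\noindent\emph{The limiting profile.} We claim that the random measure $\theta^{-1}\sum_{j\in I}\delta_{x_j-\nu\log\theta}$ converges vaguely, in probability, to a deterministic limit that depends only on $\zeta$. This is a constrained equilibrium problem of the kind studied in \cite{DS}.

Any limit in law has a density $\sigma$ with $0\le\sigma\le\xi_0'$, where $\xi_0=be^{x/\nu}$. By \eqref{block}, its mass on unit intervals has bounded mean, so it grows at most polynomially almost surely. The spacing bound controls the singularity of $v$, and \eqref{block} controls its tail. Hence $V_j/\theta$ converges locally uniformly to $v*\sigma$.

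Fix $C_0$. By \eqref{odds}, with probability tending to one, all $j\le C_0\theta$ satisfy $V_j\le\theta+\sqrt\theta$ if $j\in I$, and $V_j\ge\theta-\sqrt\theta$ if $j\notin I$. Therefore
\[
v*\sigma\le1\ \text{ where }\sigma>0,\qquad v*\sigma\ge1\ \text{ where }\sigma<\xi_0' .
\]
Two such densities satisfy $(\sigma_1-\sigma_2)\,v*(\sigma_1-\sigma_2)\le0$ pointwise. Multiply by $e^{-2\delta x}$ and integrate. The integral converges absolutely, because $v*\sigma_i$ grows at most polynomially. We have
\[
\hat v(\om)=\frac{4\pi\sinh\frac12\pi\nu\om\,\sinh\frac12\pi\eta\om}{\om\sinh\frac12\pi\om},
\]
whose logarithmic derivative is bounded in a strip around $\R$. Hence $\Re\hat v(\om+i\delta)>0$ for small $\delta$, and Plancherel's formula gives $\sigma_1=\sigma_2$. This proves the claim.

\smallskip\noindent\emph{Proof of {\rm(ii)}.} By (i) we may set all exceptional weights equal to $1$. Interpolate the others as $\xi'(\la_j)\rho(\la_j)^t$ and $\tilde\xi'(\mu_j)\rho(\mu_j)^{-t}$. The logarithm of the ratio becomes
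\[
\int_0^1dt\,\Bigl(\sum_jg_j\log\rho(\la_j)-\sum_j\tilde g_j\log\rho(\mu_j)\Bigr),
\]
with sums over the non-exceptional roots. By \eqref{rho}, $\log\rho$ and its derivative are $O(1/j)$ near the $j$th root from either edge.

Fix a small $\delta$. By \eqref{hole}, the first and last $\delta\theta$ roots contribute $O(\delta^\nu)$. For the other roots write $g_j=1-(1-g_j)$. The terms coming from $1$ cancel between the two sums up to $O(1/(\delta\theta))$, because $|n-\tilde n|\le C$. By \eqref{block}, the terms with $1-g_j$ and $\min(j,N+1-j)\ge\theta/\delta$ contribute $O(\delta)$.

There remains the range $\delta\theta\le j\le\theta/\delta$ and its mirror image. There the function $\theta\log\rho$, written in the variable $x-\nu\log\theta$, is bounded together with its derivative. By the claim, the two sums over this range differ by $o(1)$. Letting $\delta\to0$ finishes the proof.
\end{proof}

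\end{document}
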